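\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\s}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\LR}[1]{\langle #1\rangle}
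\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Dynamics for NLS with a generic potential]{Global dynamics at small mass \\ for the nonlinear Schr\"odinger equation \\ with a generic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on $\R^3$ with a Schwartz potential from an open dense set, with any number of negative eigenvalues. Every $H^1$ solution with small mass and energy below the threshold of the large solitons either blows up in finite time in both directions, or resolves into one small soliton and a free wave. No symmetry or spatial decay of the data is assumed. Slightly above that energy, the only further possibility in each time direction is trapping near a rescaled ground state of the equation without potential. The proof includes the genericity, with respect to the potential, of the nonlinear Fermi golden rule of every order.
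\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
The long-time behavior of large solutions is best understood for dispersive equations whose solitons are all unstable. A model case is
\begin{equation}\label{free}
 i\dot u-\De u=\s|u|^2u,\qquad u:\R^{1+3}\to\C,\qquad \s=\pm1,
\end{equation}
with mass $\bM(u)=\frac12\|u\|_2^2$ and energy $\bE^0(u)=\frac12\|\na u\|_2^2-\frac\s4\|u\|_4^4$. Let $Q$ be the positive radial $H^1$ solution of $-\De Q+Q=Q^3$. We shall use three theorems on $H^1$ solutions of \eqref{free}. The last two grew out of the work of Kenig and Merle \cite{KM}.
\begin{itemize}
\item[(F1)] If $\s=-1$, every solution scatters in $H^1$ as $t\to\pm\I$ (Ginibre and Velo \cite{GV}).
\item[(F2)] If $\s=1$, $\|u(0)\|_2\|\na u(0)\|_2<\|Q\|_2\|\na Q\|_2$ and $\bM(u)\bE^0(u)<\bM(Q)\bE^0(Q)$, then $u$ is global and scatters as $t\to\pm\I$ (Duyckaerts, Holmer and Roudenko \cite{DHR}).
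\item[(F3)] If the last inequality in (F2) is replaced by equality, then $u$ is global and scatters in at least one time direction (Duyckaerts and Roudenko \cite{DR}).
\end{itemize}
When the first inequality in (F2) is reversed, the solution blows up in finite time. For data with neither symmetry nor finite variance, this was proved only recently by Yang \cite{Yang}. Radial solutions slightly above the threshold were classified by Nakanishi and Schlag \cite{NS}.

A potential with negative eigenvalues adds small solitons to this picture, one family for each simple eigenvalue. If there is one eigenvalue, solutions that are small in $H^1$ converge to that family up to radiation \cite{GNT}. If there are several, the discrete modes have to shed mass through a nonlinear resonance with the continuous spectrum, the Fermi golden rule of Sigal \cite{Si}. Assuming that this resonance is non-degenerate, Tsai and Yau \cite{TY}, Soffer and Weinstein \cite{SW}, and in general Cuccagna and Maeda \cite{CM1,CM3,CM4} showed that small solutions select a single soliton.

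Nakanishi \cite{N1} connected the two theories. For a radial potential with a single eigenvalue, he proved that radial solutions of small mass below the energy of the large solitons either blow up or scatter to the small ones. In \cite{N2} he went slightly above that energy, again for radial data and one eigenvalue. Masaki, Murphy and Segata \cite{MMS} removed the symmetry from \cite{N1}, keeping the single eigenvalue. They obtained growth of the $H^1$ norm in place of finite time blow-up, and their defocusing result assumes the absence of excited solitons. For large solutions coupled to a resonant discrete mode, the closest result we know concerns an NLS--ODE model \cite{CM2}.

\subsection{Setting and the main results}
Let $V$ be a real Schwartz function on $\R^3$, and consider
\begin{equation}\label{NLSP}
 i\dot u+Hu=\s|u|^2u,\qquad H:=-\De+V,\qquad \s=\pm1.
\end{equation}
The phase space is $\cH=H^1(\R^3)$. In parallel we treat the \emph{radial class}, where $V$ is radial, $\cH$ is the radial subspace of $H^1$, and only radial eigenfunctions of $H$ are counted. The energy and the virial functional are
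\[
 \bE(u):=\bE^0(u)+\frac12\int V|u|^2dx,\qquad
 \bK(u):=\int|\na u|^2-\frac{x\cdot\na V}{2}|u|^2-\frac{3\s}4|u|^4\,dx.
\]
For small $\mu>0$ define the threshold
\begin{equation}\label{def E*}
 \sE_*(\mu):=\inf\{\bE(\fy)\mid \fy\in\cH,\ \bM(\fy)=\mu,\ \bK(\fy)=0,\ \|\na\fy\|_2>1\}.
\end{equation}
It is $+\I$ if $\s=-1$, and it is $\bM(Q)\bE^0(Q)/\mu+O(\mu)$ if $\s=1$. In the focusing settings of \cite{N1,MMS} it equals the first excited energy, by \cite[Proposition 2.5]{N1} and \cite[Theorem 2.4]{MMS}, so we call it the excited energy.

Our hypotheses (A1)--(A3) on $V$ are stated in Section \ref{ss:V}. They put no bound on the number $N\ge0$ of eigenvalues, and for $N\le1$ they say only that zero is neither an eigenvalue nor a resonance. Each eigenfunction $\phi_j$ generates small solitons $\Phi_j[z]=z\phi_j+O(|z|^3)$, $z\in\C$; see Section \ref{ss:small}. We say that $u$ \emph{scatters to a small soliton} as $t\to\I$ if there are $j$, $u_+\in\cH$ and a $C^1$ function $z(t)$ such that $|z(t)|$ converges and
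\[
 \lim_{t\to\I}\|u(t)-\Phi_j[z(t)]-e^{-it\De}u_+\|_{H^1}=0.
\]
The soliton may be zero, and it is absent if $N=0$. The definition for $t\to-\I$ is the same, possibly with another $j$.

\begin{thm}\label{main}
Assume {\rm(A1)--(A3)}. There is $\mu_\star>0$ with the following property. Let $u$ solve \eqref{NLSP} with $u(0)\in\cH$, $0<\bM(u)\le\mu_\star$ and $\bE(u)<\sE_*(\bM(u))$. If
\begin{equation}\label{bup}
 \s=1,\qquad \|\na u(0)\|_2>1,\qquad \bK(u(0))<0,
\end{equation}
then $u$ blows up in finite time in both directions. Otherwise $u$ is global, and it scatters to a small soliton as $t\to\I$ and as $t\to-\I$.
\end{thm}

The next theorem crosses the threshold.

\begin{thm}\label{above}
Assume {\rm(A1)--(A3)} and $\s=1$. For every $\de>0$ there is $\e_\star>0$ such that each solution in $\cH$ with
\[
 0<\bM(u)\le\e_\star,\qquad \bM(u)\bE(u)\le\bM(Q)\bE^0(Q)+\e_\star
\]
has one of the following behaviors in positive time, and likewise in negative time.
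\begin{enumerate}
\item It blows up in finite time.
\item It scatters to a small soliton.
\item It is global in that direction and, with $\ka:=\bM(u)/\bM(Q)$, for all large $t$
\[
 \inf_{\te\in\R,\ y\in\R^3}\|\ka u(t,\ka\,\cdot+y)-e^{i\te}Q\|_{H^1}<\de.
\]
\end{enumerate}
\end{thm}

Finally, the hypotheses hold for a generic potential.

\begin{thm}\label{generic}
The potentials satisfying {\rm(A1)--(A3)} form an open dense subset of the real Schwartz space. In the radial class, they form an open dense subset of its radial subspace.
\end{thm}

Thus, for generic Schwartz potentials, the dichotomy of \cite{N1} holds with neither the radial symmetry nor the restriction to one eigenvalue. The finite time blow-up improves \cite{MMS} already for $N=1$. Theorem \ref{above} extends the trichotomy of \cite{N2}. It applies also to $V=0$, where scaling removes the mass constraint, and we know of no earlier non-radial version even in that case. The higher order Fermi golden rule is an assumption in \cite{CM1,CM3,CM4}. The genericity results in \cite{BC,CM3} vary the Taylor coefficients of the nonlinearity, whereas in Theorem \ref{generic} the nonlinearity is the fixed cubic one.

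We do not remove the smallness of the mass. We also do not treat the rougher potentials allowed in \cite{N1,MMS}, nor the manifold structure of the trapped set obtained for radial data in \cite{NS,N2}.

\subsection{Difficulties and ideas in the proof}
The scattering proofs in \cite{N1,MMS} rest on a profile decomposition for the equation linearized around a small soliton. With several eigenvalues the discrete modes keep emitting radiation, which is hard to fit into that scheme. We use no profile decomposition. Proposition \ref{crit} shows that a solution of small mass scatters as soon as its linear evolution from some time is small in $L^8_tL^4_x$, and the smallness required does not depend on the energy. Its proof uses the refined profile of Cuccagna and Maeda \cite{CM3,CM4}. The damping of the discrete modes is obtained directly from the $L^2$ bound on the radiation and Plancherel's theorem.

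To verify this criterion we split the Duhamel integral into the distant and the recent past, as Tao \cite{Tao} and Dodson and Murphy \cite{DM} do. Weak limits at late times carry no incoming radiation. Limits taken far from the origin lie below the threshold of \eqref{free}, as observed in \cite{MMS}, so they vanish by (F1) and (F2). A virial identity then produces long time intervals on which the solution is small in $L^4_x$.

For the blow-up we use the mass-dependent virial multiplier of Yang \cite{Yang}. Its size diverges as the energy approaches the threshold, so the force $\na V$ cannot be absorbed there. We observe that near $Q$ the errors in Yang's identity come only from the tail of the solution. This gives a one-pass theorem in the sense of \cite{NS} without symmetry. It follows that global solutions are bounded, and below the threshold a bounded solution satisfying \eqref{bup} is excluded as in Du, Wu and Zhang \cite{DWZ}.

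The Fermi golden rule coefficients are sums of many terms of unknown sign, but they are analytic along lines of compactly supported potentials. We follow such a line until it almost produces a point interaction, in the sense of \cite{AGHH}. In that limit all the terms have the same sign.

\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p$ norm in space, $(f|g):=\int f\bar g\,dx$ and $\LR{f|g}:=\re(f|g)$. The space $\Sigma:=\{f\mid\LR{x}^2f\in H^3(\R^3)\}$ is an algebra contained in $W^{1,1}\cap W^{1,\I}$. Implicit constants may depend on $V$. Since $\bar u(-t)$ is a solution whenever $u(t)$ is, we consider only positive times. We use freely the local $H^1$ theory \cite{Caz}, including uniqueness in $L^\I_tH^1$, stability, and persistence of regularity and decay.

\subsection{Assumptions on $V$}\label{ss:V}
The first assumption is
\begin{itemize}
\item[(A1)] Zero is neither an eigenvalue nor a resonance of $H$ on $\R^3$.
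\end{itemize}
Then $H$ has finitely many eigenvalues, all negative. Let $P_c$ be the projection onto its continuous spectrum. By Yajima's theorem on the wave operators \cite{Yaj},
\begin{equation}\label{disp}
 \|e^{itH}P_cf\|_p\lec|t|^{-3(1/2-1/p)}\|f\|_{p'}\qquad(2\le p\le\I),
\end{equation}
and $e^{itH}P_c$ satisfies the Strichartz estimates in $L^2$ and in $H^1$, including the endpoint \cite{KT}. By the limiting absorption principle \cite{Ag}, the spectral measure of $f\in\Sigma$ has the continuous density $\pi^{-1}\im((H-\la-i0)^{-1}f|f)$ on $\la>0$.

Suppose that the eigenvalues $e_1<\dots<e_N$ are simple, with real normalized eigenfunctions $\phi_j$. Put
\[
 \Lambda:=\Big\{m\in\Z^N\ \Big|\ \sum_jm_j=1\Big\},\qquad |m|:=\sum_j|m_j|,\qquad \la_m:=\sum_jm_je_j,
\]
and denote the unit vectors by $\one_j$. Note that $|m|$ is odd on $\Lambda$. Write $n\prec m$ if $|n_j|\le|m_j|$ for all $j$ and $|n|<|m|$. Define
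\[
 \cM:=\{m\in\Lambda\mid \la_n\le0\text{ for all $n\in\Lambda$ with }n\prec m\},
\]
\[
 \cR:=\{m\in\cM\mid\la_m>0\},\qquad \cN:=\cM\setminus\cR.
\]
If $n\prec m\in\cM$, then $n\in\cN$. If $m\in\Lambda\setminus\cM$, then $n\prec m$ for some $n\in\cR$. Moreover,
\begin{equation}\label{two modes}
 \la_{(l+1)\one_k-l\one_j}>0\qquad\text{for $j<k$ and large $l$.}
\end{equation}
An index $m\in\Lambda$ with large $|m|$ has both a large positive and a large negative entry, so \eqref{two modes} shows that $\cM$ is finite. The second assumption is
\begin{itemize}
\item[(A2)] The eigenvalues are simple, and the numbers $\la_m$, $m\in\cM$, are distinct and non-zero.
\end{itemize}
Starting from $\phi_{\one_j}:=\phi_j$, define real functions in $\Sigma$ by induction on $|m|\ge3$:
\begin{equation}\label{def G}
 G_m:=\sum\phi_a\phi_b\phi_c\quad(m\in\cM),\qquad \phi_m:=(H-\la_m)^{-1}G_m\quad(m\in\cN).
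\end{equation}
The sum runs over all $(a,b,c)\in\Lambda^3$ with $a-b+c=m$ and $|a|+|b|+|c|=|m|$. Such triples satisfy $a,b,c\prec m$. There is at least one: take $b=\one_j$ and $c=\one_k$ with $m_j<0<m_k$. The last assumption is the Fermi golden rule of \cite{CM3,CM4}:
\begin{itemize}
\item[(A3)] $\Gamma_m:=\im((H-\la_m-i0)^{-1}G_m|G_m)>0$ for every $m\in\cR$.
\end{itemize}
The number $\Gamma_m$ is always non-negative, and it does not depend on the signs of the $\phi_j$.

\section{Standing waves}
\subsection{Energy functionals}
For a solution of \eqref{NLSP} we have $\p_t|u|^2=-2\na\cdot\im(u\na\bar u)$. If $a(x)$ is real with bounded derivatives of orders one to four, then
\begin{equation}\label{virial}
\begin{split}
 \frac d{dt}\int\na a\cdot\im(u\na\bar u)\,dx=\bW_a(u):={}&\int2\sum_{k,l}\p_k\p_la\,\re(\p_ku\,\p_l\bar u)-\frac{\De^2a}2|u|^2\\
 &\qquad-\frac{\s\De a}2|u|^4-\na a\cdot\na V|u|^2\,dx.
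\end{split}
\end{equation}
For $a=|x|^2/2$ the functional $\bW_a$ is $2\bK$. Recall from \cite{W1} that $\bE^0(Q)=\|\na Q\|_2^2/6$ for $\s=1$, and
\begin{equation}\label{GN}
 \|\fy\|_4^4\le\frac43\,\frac{\|\fy\|_2\|\na\fy\|_2}{\|Q\|_2\|\na Q\|_2}\,\|\na\fy\|_2^2.
\end{equation}
Put $\sE^0(\mu):=\bM(Q)\bE^0(Q)/\mu$, $\fy^\tau(x):=\tau^{3/2}\fy(\tau x)$ and
\[
 \bI(\fy):=\bE(\fy)-\frac13\bK(\fy)=\frac16\|\na\fy\|_2^2+\frac16\int(3V+x\cdot\na V)|\fy|^2dx.
\]
The functional $\bI$ is weakly lower semicontinuous on $H^1$. The following facts are essentially in \cite{N1,MMS}. We prove them to make clear that the spectrum of $H$ plays no role.

\begin{lem}\label{var}
The following hold for small $\mu>0$ and $0<\bM(\fy)\le\mu$.
\begin{enumerate}
\item If $\bK(\fy)\le0$, then either $\|\fy\|_{H^1}^2\lec\mu$, or $\s=1$ and $\|\na\fy\|_2^2\gec1/\mu$.
\item If $\s=1$, $\fy\in\cH$, $\bK(\fy)\le0$ and $\|\na\fy\|_2>1$, then $\bI(\fy)\ge\sE_*(\mu)$.
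\item If $\s=1$, then $|\sE_*(\mu)-\sE^0(\mu)|\lec\mu$. If also $\cH=H^1$, then $\sE_*(\mu)\le\sE^0(\mu)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h:=\|\na\fy\|_2^2$. If $\bK(\fy)\le0$, then $h\lec\mu+\mu^{1/2}h^{3/2}$ by \eqref{GN}, and the last term is absent for $\s=-1$. This gives (1).

Let $\s=1$. We have $\tau\p_\tau\bE(\fy^\tau)=\bK(\fy^\tau)$. Since $(x\cdot\na)^kV$ is bounded for $k\le2$, in the range $\tau^2h\ge1$ we also have
\[
 \tau^4\p_\tau[\tau^{-3}\bK(\fy^\tau)]=-\tau^2h+O(\mu)<0,\qquad \tau\p_\tau\bI(\fy^\tau)=\tau^2h/3+O(\mu)>0.
\]
By (1), $\bK(\fy^\tau)>0$ at $\tau^2h=1$. Hence $\bK(\fy^\tau)$ has exactly one zero $\tau_*$ in this range, where it becomes negative and $\bE(\fy^\tau)$ is maximal.

Under the hypotheses of (2), $\tau_*\le1$. If $\bM(\fy)=\mu$, this gives $\bI(\fy)\ge\bI(\fy^{\tau_*})=\bE(\fy^{\tau_*})\ge\sE_*(\mu)$. If $\bM(\fy)<\mu$, fix $\tau>1$, so that $\bK(\fy^\tau)<0$. Choose bounded $c_n$ such that $\psi_n:=\fy^\tau+c_nn^{-3/2}Q(\cdot/n)$ has mass $\mu$. Then $\bK(\psi_n)\to\bK(\fy^\tau)$ and $\bI(\psi_n)\to\bI(\fy^\tau)$. Apply the previous case to $\psi_n$, and let $n\to\I$ and then $\tau\to1$.

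For (3), we have shown that
\[
 \sE_*(\mu)=\inf_{\fy\in\cH,\ \bM(\fy)=\mu}\ \max_{\|\na\fy^\tau\|_2\ge1}\bE(\fy^\tau).
\]
By \eqref{GN}, the same expression with $\bE^0$ equals $\sE^0(\mu)$, and $|\bE-\bE^0|\lec\mu$. If $\cH=H^1$, take $\fy=\ka^{-1}Q((\cdot-y)/\ka)$ with $\ka=\mu/\bM(Q)$. Then $\tau_*=1+O(\mu)$ uniformly in $y$, so the potential energy of $\fy^{\tau_*}$ vanishes as $|y|\to\I$.
\end{proof}

\begin{lem}\label{invar}
Let $\s=1$, and let $u$ be a solution in $\cH$ with $\bM(u)=\mu$ small and $\bE(u)<\sE_*(\mu)$. If \eqref{bup} holds, then $\bK(u(t))\le-3(\sE_*(\mu)-\bE(u))$ throughout the lifespan. Otherwise $u$ is global, bounded in $H^1$, and
\begin{equation}\label{I bound}
 \sup_t\bI(u(t))\le\max(\bE(u),1)<\sE_*(\mu).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{def E*} and Lemma \ref{var}(1), the set $\{\bK(\fy)<0,\ \|\na\fy\|_2>1\}$ is both open and closed in $\{\bM=\mu,\ \bE<\sE_*(\mu)\}$. So it is invariant under the flow. On this set, use $\bK=3(\bE-\bI)$ and Lemma \ref{var}(2). Outside it, either $\bK\ge0$ and so $\bI\le\bE$, or $\|\na\fy\|_2\le1$ and so $\bI\le1$.
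\end{proof}

\subsection{Distance to $Q$}
For $v\in H^1$ put
\[
 d(v):=\inf_{\te,y}\|v-e^{i\te}Q(\cdot-y)\|_{H^1},\qquad \alpha(v):=\|\na v\|_2^2-\|\na Q\|_2^2.
\]
The next estimate is in \cite{DR} when the energy is exactly $\bE^0(Q)$.

\begin{lem}\label{dist}
Let $\s=1$, $\|v\|_2=\|Q\|_2$ and $\bE^0(v)\le\bE^0(Q)+\e$ with $\e\ge0$. Then $d(v)\lec|\alpha(v)|+\sqrt\e$.
\end{lem}
\begin{proof}
Since $d^2\lec1+|\alpha|$, we may assume that $|\alpha|+\e$ is small. Then $v$ is almost extremal in \eqref{GN}, so $d(v)$ is small by concentration compactness and the uniqueness of $Q$. Choose $\te,y$ minimizing the $L^2$ distance, and write $v=e^{i\te}(Q+w)(\cdot-y)$. Then $w$ is small in $H^1$ and $\LR{w|iQ}=\LR{w|\p_kQ}=0$. Under these conditions the Hessian $B$ of $\bE^0+\bM$ at $Q$ satisfies
\[
 B(w,w)\ge c\|w\|_{H^1}^2-C\LR{w|\De Q}^2,
\]
see \cite{W2} and \cite[Section 2]{DR}. On the other hand $B(w,w)\le2\e+O(\|w\|_{H^1}^3)$ and $\alpha=-2\LR{w|\De Q}+\|\na w\|_2^2$. Hence $\|w\|_{H^1}^2\lec\alpha^2+\e$.
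\end{proof}

\subsection{Small solitons}\label{ss:small}
For $z\in\C^N$ and $m\in\Lambda$, let $z^m$ be the product of the factors $z_j^{m_j}$ for $m_j\ge0$ and $\bar z_j^{\,|m_j|}$ for $m_j<0$. Put
\[
 \Pi(z):=\sum_{m\in\cR}|z^m|,\qquad \tilde G_m:=\s^{(|m|-1)/2}G_m.
\]
The following is the refined profile of \cite{CM3,CM4}. We include the short construction because (A2) is weaker than the rational independence assumed there.

\begin{lem}\label{profile}
Assume {\rm(A2)}. There are smooth maps $\Phi(z)\in\Sigma$ and $\varpi(z)\in\R^N$, defined for small $z\in\C^N$, such that $\Phi(z)=\sum_jz_j\phi_j+O(|z|^3)$, $\varpi_j=e_j+O(|z|^2)$, and
\begin{equation}\label{prof eq}
 iD\Phi(z)[i\varpi z]+H\Phi-\s|\Phi|^2\Phi=-\sum_{m\in\cR}z^m\tilde G_m-r(z),\qquad \|r(z)\|_\Sigma\lec|z|^2\Pi(z).
\end{equation}
Here $\varpi z:=(\varpi_jz_j)_j$, and $D$ is the real derivative.
\end{lem}
\begin{proof}
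Let $s:=(|z_j|^2)_j$. We look for $\Phi=\sum_{m\in\cN}z^m\psi_m(s)$ with real $\psi_m\in\Sigma$, and for $\varpi=\varpi(s)$. Then $|\Phi|^2\Phi=\sum_{m\in\Lambda}z^mg_m$, where
\[
 g_m:=\sum_{\substack{a,b,c\in\cN\\a-b+c=m}}\psi_a\psi_b\psi_c\prod_js_j^{(|a_j|+|b_j|+|c_j|-|m_j|)/2}
\]
is a polynomial in $(s,\psi)$. The equations $(H-m\cdot\varpi)\psi_m=\s g_m$ for $m\in\cN$ follow from the fixed point system
\begin{align*}
 \varpi_j&=e_j-\s(g_{\one_j}|\phi_j),\\
 \psi_{\one_j}&=\phi_j+\s(H-\varpi_j)^{-1}[g_{\one_j}-(g_{\one_j}|\phi_j)\phi_j],\\
 \psi_m&=\s(H-m\cdot\varpi)^{-1}g_m\qquad(m\in\cN,\ |m|\ge3),
\end{align*}
where the first inverse is taken on $\phi_j^\perp$. By (A2), the right side is smooth for $\varpi$ near $(e_j)_j$.

At $s=0$ we have $g_{\one_j}=0$, and $g_m$ involves only those $\psi_n$ with $n\prec m$. So at $s=0$ the system has the solution $\varpi_j=e_j$, $\psi_m=\s^{(|m|-1)/2}\phi_m$, and the derivative of its right side in $(\varpi,\psi)$ is nilpotent. The implicit function theorem gives a smooth solution for small $s$.

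The left side of \eqref{prof eq} now equals $-\s\sum_{m\notin\cN}z^mg_m$. For $m\in\cR$ we have $\s g_m=\tilde G_m+O(|s|)$. For $m\notin\cM$ we have $|z^m|\le|z|^2\Pi(z)$.
\end{proof}

Since $\Pi$ vanishes on the coordinate axes, $\Phi_j[z]:=\Phi(z\one_j)$ satisfies $(H-\varpi_j)\Phi_j=\s|\Phi_j|^2\Phi_j$ for small $z\in\C$. These are the small solitons. Their mass is a strictly increasing function of $|z|$.

\section{Blow-up below the excited energy}
In this section $\s=1$, and (A1)--(A3) are not needed. For a solution $u$ put
\begin{equation}\label{rescale}
 v(t,x):=\ka u(\ka^2t,\ka x),\qquad \ka:=\bM(u)/\bM(Q),\qquad V_\ka(x):=\ka^2V(\ka x).
\end{equation}
Then $v$ solves \eqref{NLSP} with the potential $V_\ka$. For any given $\e>0$ we have
\begin{equation}\label{normal}
 \|v\|_2=\|Q\|_2,\qquad \sup_t\bE^0(v(t))\le\bE^0(Q)+\e,\qquad \|V_\ka\|_{W^{1,\I}}\le\e,
\end{equation}
provided that $\bM(u)$ and $\bM(u)\bE(u)-\bM(Q)\bE^0(Q)$ are less than a positive number depending on $\e$ and $V$. We abbreviate $d(t):=d(v(t))$ and $\alpha(t):=\alpha(v(t))$.

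\subsection{Yang's multiplier}
Let $\varrho\ge0$ be a non-zero Schwartz function on $\R$ with $\sqrt\varrho\in H^1$, and put
\[
 F(s):=\int_{-\I}^s\varrho,\qquad \varrho_*(s):=\sup_{r>0,\ \pm}\frac2{r^2}\int_0^r(r-s')\varrho(s\pm s')\,ds'.
\]
The function $\varrho_*$ is positive and Lipschitz, and $\varrho_*\ge\varrho$. For $\te>0$, let $g_\te$ be the point nearest to $F/\te$, in the $L^2$ distance, of the closed convex set $\{g\in F/\te+L^2(\R)\mid g'\le1\}$.

\begin{lem}[{Yang \cite[Lemmas 2.1 and 2.2]{Yang}}]\label{yang}
The function $g_\te$ is Lipschitz and $0\le g_\te\le\|\varrho\|_1/\te$. Almost everywhere, $g_\te'=1$ on $\{\varrho_*>\te\}$ and $g_\te'=\varrho/\te$ on $\{\varrho_*\le\te\}$. Moreover $\int|\varrho_*'|^2/\varrho_*\lec\int|(\sqrt\varrho)'|^2$ with an absolute constant.
\end{lem}

Still following \cite{Yang}, let $L>1$, $\te_0=e^{-L}\te_1$ and $X:=L^{-1}\int_{\te_0}^{\te_1}g_\te\,d\te/\te$. With $\omega:=\min(\te_1,\max(\varrho_*,\te_0))$, the lemma gives
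\[
 LX'=\log(\omega/\te_0)+\varrho\,(\omega^{-1}-\te_1^{-1}),\qquad L|X''|\le(|\varrho'|+|\varrho_*'|)/\varrho_*.
\]
Therefore
\begin{equation}\label{mult}
\begin{gathered}
 0\le X\le\|\varrho\|_1/\te_0,\qquad 0\le X'\le1,\qquad X'=1\text{ on }\{\varrho_*\ge\te_1\},\\
 \|\sqrt\varrho\,X''\|_2\lec L^{-1}\|(\sqrt\varrho)'\|_2.
\end{gathered}
\end{equation}

\subsection{A one-pass theorem without symmetry}
The point of the next lemma is that $L$ can be kept fixed however close the solution comes to $Q$.

\begin{lem}\label{pass}
Let $\rho>0$ be small, and let $v$ be a solution on $[t_1,t_2]$ satisfying \eqref{normal} with $\e=\rho^3$. If $d(t)\ge\rho$ and $\alpha(t)>0$ on $[t_1,t_2]$, then
\[
 t_2-t_1\lec\rho^{-1},\qquad \int_{t_1}^{t_2}d(t)\,dt\lec\rho^{-1/2}(d(t_1)+d(t_2)).
\]
\end{lem}
\begin{proof}
Approximating $v(t_1)$ by Schwartz functions of the same mass, we may assume that $v$ is a Schwartz solution. This costs a harmless factor $2$ in the hypotheses on $d$ and $\e$. Lemma \ref{dist} and $d^2\lec1+\alpha$ give
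\begin{equation}\label{al d}
 \alpha\gec d+d^2\gec\rho.
\end{equation}
For $k=1,2,3$, let $\varrho_k(t,s)$ and $p_k(t,s)$ be the integrals of $|v|^2$ and of $\im(v\,\p_k\bar v)$ over the plane $x_k=s$. By the Schwarz inequality, $|\p_s\sqrt{\varrho_k}|^2\le\int_{x_k=s}|\p_kv|^2$. Let $F_k,X_k$ be associated with $\varrho_k$ as above, with $\te_1:=\sqrt\rho$ and a large absolute constant $L$ chosen below. Put
\[
 J(t):=\sum_k\int_\R X_kp_k\,ds.
\]
Since $Q$ is real, $\|\im(v\na\bar v)\|_1\lec d$. Hence
\begin{equation}\label{J bound}
 |J|\lec e^L\rho^{-1/2}d.
\end{equation}

We have $\p_tF_k=-2p_k$, so the convex sets defining $g_\te$ do not depend on $t$. The projection onto a closed convex set is Lipschitz and monotone. Hence $X_k(t)-X_k(t_1)$ is a Lipschitz curve in $L^2$, and
\[
 \int p_k\,\p_tX_k\,ds=-\frac12\int\p_tF_k\,\p_tX_k\,ds\le0
\]
for almost every $t$. This is Yang's observation.

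Let $\Omega_k:=\{x\in\R^3\mid(\varrho_k)_*(x_k)<\te_1\}$. We apply the local momentum identity behind \eqref{virial}, integrate the bi-Laplacian term by parts once, and use \eqref{mult}. This gives
\[
 J'\le2\|\na v\|_2^2-\frac32\|v\|_4^4+\frac12\sum_k\Big[\int_{\Omega_k}|v|^4dx+\int_\R X_k''\,\p_s\varrho_k\,ds\Big]+\frac{C\e}{\te_0}.
\]
The first two terms add up to $6\bE^0(v)-\|\na v\|_2^2\le-\alpha+C\e$. The two-dimensional Gagliardo--Nirenberg inequality on each plane gives $\int_{\Omega_k}|v|^4\lec\te_1\|\na v\|_{L^2(\Omega_k)}^2$. Since $X_k''=0$ almost everywhere on $\{(\varrho_k)_*\ge\te_1\}$, the last bound in \eqref{mult} gives
\[
 \Big|\int X_k''\,\p_s\varrho_k\,ds\Big|\lec L^{-1}\|\na v\|_2\|\na v\|_{L^2(\Omega_k)}.
\]

We claim that, with an absolute constant,
\begin{equation}\label{tail}
 \|\na v\|_2\|\na v\|_{L^2(\Omega_k)}\lec d+d^2.
\end{equation}
This is trivial if $d$ exceeds a small absolute constant. Otherwise take $\te,y$ with $\|v-e^{i\te}Q(\cdot-y)\|_{H^1}\le2d$. Then $\int_{|s-y_k|<1}\varrho_k\,ds\gec1$. Taking $r=2(1+|s-y_k|)$ in the definition of $(\varrho_k)_*$, we get $(\varrho_k)_*(s)\gec(1+|s-y_k|)^{-1}$. Hence $|x-y|\gec1/\te_1$ on $\Omega_k$. The exponential decay of $\na Q$ yields $\|\na v\|_{L^2(\Omega_k)}\lec d+\te_1^2\lec d$, which proves \eqref{tail}.

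Altogether,
\[
 J'\le-\alpha+C(\sqrt\rho+L^{-1})(d+d^2)+Ce^L\rho^{5/2}.
\]
Fix $L$ large, and then take $\rho$ small. By \eqref{al d} and \eqref{J bound},
\[
 -J'\gec d+d^2\gec\rho(1+J^2).
\]
Integrating $(\arctan J)'$ gives the first assertion. Integrating $J'$ and using \eqref{J bound} gives the second.
\end{proof}

\begin{prop}\label{bounded}
Let $\de>0$ be small, and let $v$ be a solution on $[0,\I)$ satisfying \eqref{normal} with $\e=\de^9$. Then for every sufficiently large $t$, either $d(t)<\de$ or $\alpha(t)\le-c\de$, where $c>0$ is an absolute constant. In particular $\limsup_{t\to\I}\|v(t)\|_{H^1}\le\|Q\|_{H^1}+\de$.
\end{prop}
\begin{proof}
Let $\rho:=\de^3$. By Lemma \ref{dist}, $|\alpha|\gec d$ whenever $d\ge\rho$. By Lemma \ref{pass}, every component of $\{t\ge0\mid d(t)>\rho,\ \alpha(t)>0\}$ is bounded. So it suffices to show that $d<\de$ on each component $(t_1,t_2)$ not containing $0$. There $d(t_1)=d(t_2)=\rho$, and hence
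\begin{equation}\label{int d}
 \int_{t_1}^{t_2}d(t)\,dt\lec\de^{3/2}.
\end{equation}
The local stability theory around the solution $e^{-it}Q$ of \eqref{free}, with $V_\ka v$ as an error term, gives an absolute constant $C_1\ge1$ such that $d(t')\le C_1(d(t)+\e)$ whenever $|t-t'|\le1$ and $d(t)$ is small. Suppose that $d(t_*)=\de$ for some $t_*\in(t_1,t_2)$. Then $d\ge\de/(2C_1)>\rho$ on $[t_*,t_*+1]$, so this interval lies in $(t_1,t_2)$. This contradicts \eqref{int d} for small $\de$.
\end{proof}

\subsection{Proof of the blow-up in Theorem \ref{main}}
Suppose that $u$ satisfies \eqref{bup} and exists for all $t\ge0$. By Lemma \ref{var}(3), Proposition \ref{bounded} applies with a fixed $\de$ if $\mu_\star$ is small. So $u$ is bounded in $H^1$ on $[0,\I)$. By Lemma \ref{invar}, $\bK(u(t))\le-k$ for some $k>0$. We conclude as in \cite{DWZ}, with constants depending on $u$.

Choose $f\in C_c^\I([0,\I))$ with $f(r)=r$ for $r\le1$, $f\ge0$ and $f'\le1$. Put $a(x):=R^2\int_0^{|x|/R}f$. The Hessian of $a$ is at most the identity, so
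\[
 \bW_a(u)\le2\bK(u)+C\|u\|_{L^4(|x|>R)}^4+CR^{-2}\le-2k+C\|\chi_Ru\|_2+CR^{-2},
\]
where $\chi_R:=\min(|x|/R,1)$. The local mass identity gives $\|\chi_Ru(t)\|_2\le o(1)+Ct/R$ as $R\to\I$. Hence there is $\gamma>0$ such that $\bW_a(u(t))\le-k$ for $0\le t\le\gamma R$ and all large $R$. At $t=0$ we have $\int a|u|^2dx=o(R^2)$ and $\p_t\int a|u|^2dx=o(R)$. Integrating \eqref{virial} twice,
\[
 0\le\int a|u(\gamma R)|^2dx\le o(R^2)-k\gamma^2R^2,
\]
which is impossible for large $R$. \qed

\section{Modulation and damping around the small solitons}
In this section and the next three we assume (A1)--(A3). The first lemma says that a resonant source cannot act for long without producing radiation of large $L^2$ norm.

\begin{lem}\label{FGR}
For every compact interval $I$ and $f_m\in C^1(I)$, $m\in\cR$,
\[
 \sum_m\|f_m\|_{L^2(I)}\lec\Big\|\int_Ie^{-itH}\sum_mf_m(t)P_c\tilde G_m\,dt\Big\|_2+\sum_m\big(\|\dot f_m-i\la_mf_m\|_{L^2(I)}+\|f_m\|_{L^\I(I)}\big),
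\]
with a constant independent of $I$.
\end{lem}
\begin{proof}
Let $\hat f_m(\la):=\int_Ie^{-it\la}f_m(t)\,dt$. The integral on the right is $W:=\sum_m\hat f_m(H)P_c\tilde G_m$. Denote the last sum by $B$. By (A2) and (A3), there are disjoint compact intervals $J_m\subset(0,\I)$, centered at $\la_m$, on which the spectral density of $G_m$ is bounded below and those of all the $G_n$ are bounded above.

By integration by parts, $i(\la-\la_m)\hat f_m$ is the Fourier transform of $1_I(\dot f_m-i\la_mf_m)$ plus boundary terms bounded by $2\|f_m\|_{L^\I}$. Hence $\|\hat f_m\|_{L^2(\R\setminus J_m)}\lec B$. By the spectral theorem,
\[
 \|\hat f_m\|_{L^2(J_m)}\lec\|1_{J_m}(H)\hat f_m(H)G_m\|_2\le\|W\|_2+C\sum_{n\ne m}\|\hat f_n\|_{L^2(J_m)}\lec\|W\|_2+B.
\]
Plancherel's theorem completes the proof.
\end{proof}

\begin{prop}\label{crit}
There is $\de_0>0$, depending only on $V$, such that any solution in $\cH$ satisfying
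\[
 \|u(T)\|_2\le\de_0,\qquad \|e^{i(t-T)H}P_cu(T)\|_{L^8_t(T,\I;L^4)}\le\de_0
\]
at some time $T$ exists for all $t\ge T$ and scatters to a small soliton as $t\to\I$.
\end{prop}
\begin{proof}
\emph{The equations.} Let $\e:=\|u(T)\|_2$. The map $z\mapsto((\Phi(z)|\phi_j))_j$ is a diffeomorphism near $0$. So throughout the lifespan we can write
\[
 u=\Phi(z)+\eta,\qquad \eta=P_c\eta,\qquad |z|+\|\eta\|_2\lec\e,
\]
with $z$ of class $C^1$. Put $\zeta:=\dot z-i\varpi z$. By \eqref{prof eq},
\begin{equation}\label{eq full}
 i\dot\eta+H\eta+iD\Phi(z)\zeta=\sum_{m\in\cR}z^m\tilde G_m+F_1+\s|\eta|^2\eta,
\end{equation}
where $F_1:=r(z)+\s(|u|^2u-|\Phi|^2\Phi-|\eta|^2\eta)$. Apart from $r$, each term of $F_1$ contains both $\Phi$ and $\eta$. Using $\|\Phi\|_\Sigma+\|\eta\|_2\lec\e$ and H\"older's inequality, we get for $k=0,1$
\begin{equation}\label{F1}
 \|F_1\|_{W^{k,6/5}}\lec\e^2(\Pi(z)+\|\eta\|_{W^{k,6}}),\qquad \|F_1\|_{4/3}\lec\e^2(\Pi(z)+\|\eta\|_4).
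\end{equation}
Now pair \eqref{eq full} with the $\phi_j$. Since $D\Phi(z)-D\Phi(0)=O(\e^2)$ in $\Sigma$ and $\|\eta\|_3^3\le\|\eta\|_2\|\eta\|_4^2$, we obtain the two bounds
\begin{equation}\label{zeta}
 |\zeta|\lec\Pi(z)+\e^2\|\eta\|_6+\e\|\eta\|_4^2,\qquad |\zeta|\lec\Pi(z)+\e^2\|\eta\|_4+\|\eta\|_4^3.
\end{equation}
Applying $P_c$ to \eqref{eq full} gives
\begin{equation}\label{eq eta}
\begin{gathered}
 i\dot\eta+H\eta=\sum_{m\in\cR}z^mP_c\tilde G_m+P_cF_2,\\
 F_2:=F_1+\s|\eta|^2\eta-i(D\Phi(z)-D\Phi(0))\zeta.
\end{gathered}
\end{equation}

\emph{Estimates at the level of $L^2$.} On a compact interval $I=[T,T']$ in the lifespan, put
\[
 S_k:=\|\eta\|_{L^\I_tH^k\cap L^2_tW^{k,6}},\qquad Y:=\|\eta\|_{L^8_tL^4},\qquad Z:=\|\Pi(z)\|_{L^2_t}.
\]
These are finite for $k=0,1$. Suppose that $Y\le1$. We have $\|\eta\|_{L^{8/3}_tW^{k,4}}\lec S_k$ and $\|\eta\|_{L^4_tL^4}^2\lec YS_0$. So \eqref{F1} and \eqref{zeta} give $\|\zeta\|_{L^2_t}\lec Z+S_0$ and
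\begin{equation}\label{F2}
 \|F_2\|_{L^2_tW^{k,6/5}+L^{8/5}_tW^{k,4/3}}\lec(\e^2+Y^2)(S_k+Z).
\end{equation}
The Strichartz estimates yield
\begin{equation}\label{Sk}
 S_k\lec\|\eta(T)\|_{H^k}+Z+(\e^2+Y^2)(S_k+Z).
\end{equation}
By \eqref{eq eta},
\[
 \int_Ie^{-itH}\sum_mz^mP_c\tilde G_m\,dt=i\big[e^{-itH}\eta\big]_T^{T'}-\int_Ie^{-itH}P_cF_2\,dt.
\]
For $m\in\cR$ we have $|m|\ge3$, so $|z^m|\lec\e^3$ and $|\p_t(z^m)-i\la_mz^m|\lec\e^2(|z^m|+|\zeta|)$. Lemma \ref{FGR} and \eqref{F2} therefore give
\[
 Z\lec\e+(\e^2+Y^2)(S_0+Z).
\]
Together with \eqref{Sk}, this shows that there is $Y_0>0$, depending only on $V$, such that for small $\e$
\begin{equation}\label{closed}
 Y\le Y_0\quad\Longrightarrow\quad S_0+Z\lec\e,\qquad S_1\lec\|\eta(T)\|_{H^1}+\e.
\end{equation}

\emph{The bound on $Y$.} By \eqref{disp} with $p=4$ and the Hardy--Littlewood--Sobolev inequality, the Duhamel operator maps $L^{8/3}_tL^{4/3}$ to $L^8_tL^4$. Suppose that $Y\le Y_0$. Then $\|\Pi(z)\|_{L^{8/3}_t}+\|\eta\|_{L^{8/3}_tL^4}\lec\e$ by \eqref{closed}. By the second bounds in \eqref{F1} and \eqref{zeta}, the right side of \eqref{eq eta} is $O(\e+Y^3)$ in $L^{8/3}_tL^{4/3}$. Also $\eta(T)-P_cu(T)=O(\e)$ in $H^1$. Hence
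\[
 Y\lec\de_0+Y^3.
\]
If $\de_0$ is small, continuity in $T'$ gives $Y\lec\de_0\ll Y_0$ on the whole forward lifespan. By \eqref{closed}, $u$ is bounded in $H^1$. So it is forward global, and \eqref{closed} holds on $[T,\I)$.

\emph{The asymptotics.} By \eqref{eq eta} and \eqref{F2}, and since $V\eta\in L^2_tW^{1,6/5}$, the function $i\dot\eta-\De\eta$ belongs to $L^2_tW^{1,6/5}+L^{8/5}_tW^{1,4/3}$ on $[T,\I)$. Hence $e^{it\De}\eta(t)$ converges in $H^1$ to some $u_+$. In particular $\eta(t)\weakto0$ and $\|\eta(t)\|_2$ converges. By mass conservation, $\|\Phi(z(t))\|_2$ converges too. If its limit is zero, then $z(t)\to0$ and we are done.

In any case $\Pi(z(t))\to0$, because $\Pi(z)\in L^2_t$ and $\dot z$ is bounded. By \eqref{two modes}, $z_jz_k\to0$ for $j\ne k$. If the above limit is positive, the continuity of $z$ then gives a single $j$ such that $z_k\to0$ for all $k\ne j$. Thus $\Phi(z)-\Phi_j[z_j]\to0$ in $H^1$, and $|z_j|$ converges because the mass of $\Phi_j[z_j]$ does.
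\end{proof}

\section{Weak limits at late times}
Let either $\ka_n\equiv1$ or $\ka_n\to0$. Put $H_n:=-\De+V_{\ka_n}$, and let $P_n$ be the projection onto its continuous spectrum. By scaling, \eqref{disp} and the $L^2$ Strichartz estimates hold for $H_n$ uniformly in $n$.

A sequence of solutions of $i\dot v_n+H_nv_n=\s|v_n|^2v_n$ on $[-T_n,\I)$ is called \emph{late} if $T_n\to\I$, the $v_n(t)$ are bounded in $H^1$ uniformly in $n$ and $t$, and
\[
 \sup_{t\ge0}\|e^{i(t+T_n)H_n}P_nv_n(-T_n)\|_4\to0.
\]
By \eqref{disp} and density, $\|e^{itH}P_c\fy\|_4\to0$ as $t\to\I$ for each $\fy\in H^1$. Hence $u(t+t_n)$ is late whenever $u$ is a solution bounded in $H^1$ on $[0,\I)$ and $t_n\to\I$. For a late sequence and $t\ge\max(\tau,0)$, Duhamel's formula reads
\begin{equation}\label{duh}
 e^{i(t-\tau)H_n}P_nv_n(\tau)=-i\s\int_{-T_n}^\tau e^{i(t-s)H_n}P_n(|v_n|^2v_n)(s)\,ds+o(1),
\end{equation}
where $o(1)$ is in $L^4$, uniformly in $t$.

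Let $y_n\in\R^3$. Since $\dot v_n$ is bounded in $H^{-1}$, a subsequence satisfies $v_n(t,\cdot+y_n)\weakto U(t)$ in $H^1$ for every $t\in\R$. If $\ka_n\equiv1$ and $y_n\equiv0$, then $U$ is an $H^1$ solution of \eqref{NLSP}. If $\ka_n\to0$ or $|y_n|\to\I$, it is an $H^1$ solution of \eqref{free}. The next two lemmas use the splitting of \eqref{duh} from \cite{Tao}.

\begin{lem}\label{no incoming}
Let $v_n$ be late, and let $\ka_n\to0$ or $|y_n|\to\I$. If $U$ scatters as $t\to-\I$, then $U=0$.
\end{lem}
\begin{proof}
Let $f$ be a Schwartz function, $f_n:=f(\cdot-y_n)$ and $L>0$. The projection of $f_n$ to the eigenfunctions of $H_n$ tends to zero, and $V_{\ka_n}(\cdot+y_n)\to0$ pointwise and boundedly. Hence $e^{-iLH_n}P_nf_n-e^{iL\De}f_n\to0$ in $L^2$. By \eqref{duh} with $t=0$ and $\tau=-L$, and by \eqref{disp} with $p=\I$,
\[
 |(e^{-iL\De}U(-L)|f)|=\lim_n|(e^{iLH_n}P_nv_n(-L)|f_n)|\lec L^{-1/2}\|f\|_1\sup_{n,s}\|v_n(s)\|_3^3.
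\]
Letting $L\to\I$, we see that the scattering state of $U$ at $t=-\I$ is zero. So is the mass of $U$.
\end{proof}

\begin{lem}\label{late small}
Let $v_n$ be late, with $\|v_n\|_2\le a$ and $\limsup_{t\to\I}\limsup_n\|v_n(t)\|_4\le b$. Then
\[
 \limsup_{\tau\to\I}\limsup_n\|e^{i(t-\tau)H_n}P_nv_n(\tau)\|_{L^8_t(\tau,\I;L^4)}\lec a^{1/3}(b^3+ab)^{2/3},
\]
with a constant depending only on $V$.
\end{lem}
\begin{proof}
Split the integral in \eqref{duh} at $s=\tau-1$. For $t\ge\tau\ge0$, the recent part is bounded in $L^4$ by
\[
 C\int_{\tau-1}^\tau(\tau-s)^{-3/4}\|v_n(s)\|_4^3\,ds.
\]
The distant part is a difference of two linear solutions, so its $L^2$ norm is at most $2a$. Since $\|v_n\|_3^3\le a\|v_n\|_4^2$, it is bounded in $L^\I$ by
\[
 Ca\int_{-T_n}^{\tau-1}(\tau-s)^{-3/2}\|v_n(s)\|_4^2\,ds.
\]
Interpolate between these two bounds. The norms $\|v_n(s)\|_4$ are uniformly bounded, so we may take the upper limits in $n$ and then in $\tau$ under the integrals. The upper limit of the $L^\I_t(\tau,\I;L^4)$ norm is therefore $O(b^3+ab)$. Now interpolate with the Strichartz bound $O(a)$ in $L^{8/3}_tL^4$.
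\end{proof}

\section{Scattering below the excited energy}
We complete the proof of Theorem \ref{main}. Let $\mu:=\bM(u)$, and suppose that \eqref{bup} fails. Then $u$ is global and bounded in $H^1$. This follows from Lemma \ref{invar} if $\s=1$, and from the conservation laws if $\s=-1$.

\begin{lem}\label{tight}
If $t_n\to\I$ and $u(t_n)\weakto\fy$ in $H^1$, then $u(t_n)\to\fy$ in $L^4$.
\end{lem}
\begin{proof}
In the radial class this is the compact Sobolev embedding. Let $\cH=H^1$, and suppose that the claim fails. By Lions' lemma, along a subsequence there are $|y_n|\to\I$ such that $u(t+t_n,\cdot+y_n)\weakto U(t)$, where $U\ne0$ solves \eqref{free}. By Lemma \ref{no incoming}, we reach a contradiction once we show that $U$ scatters. For $\s=-1$ this is (F1).

Let $\s=1$, $\mu':=\bM(U)$ and $r_n:=u(t_n)-U(0,\cdot-y_n)$. By weak convergence and the Brezis--Lieb lemma, $\bM(r_n)\to\mu-\mu'$ and
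\[
 \bE(u)=\bE^0(U)+\bE(r_n)+o(1),\qquad \bI(u(t_n))=\tfrac16\|\na U(0)\|_2^2+\bI(r_n)+o(1).
\]
By \eqref{I bound} and Lemma \ref{var}(3), $\|r_n\|_2\|\na r_n\|_2\le\frac32\|Q\|_2\|\na Q\|_2$ for small $\mu$ and large $n$. Then $\bE^0(r_n)\ge0$ by \eqref{GN}. So both $\bE(r_n)$ and $\bI(r_n)$ are at least $-C\bM(r_n)$. Using \eqref{I bound} and Lemma \ref{var}(3) again,
\[
 \max\big(\bE^0(U),\tfrac16\|\na U(0)\|_2^2\big)<\sE^0(\mu)+C(\mu-\mu')\le\sE^0(\mu').
\]
The last step holds for small $\mu$ because $\sE^0(\mu')-\sE^0(\mu)\gec(\mu-\mu')/\mu^2$. Thus $U$ satisfies both hypotheses of (F2), and it scatters.
\end{proof}

Let $a$ be smooth, radial and convex, with $a=|x|^2/2$ for $|x|\le1$ and $\p_ra$ constant for $|x|\ge2$. Put $a_n:=n^2a(x/n)$. For each $n$, the quantity differentiated in \eqref{virial} is bounded in $t$. So there is $t_n\ge n$ with $\bW_{a_n}(u(t_n))\le1/n$. Along a subsequence, $u(t+t_n)\weakto U(t)$, where $U$ solves \eqref{NLSP}. By Lemma \ref{tight}, the convergence is strong in $L^4$ for each $t$.

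The Hessian of $a_n$ is non-negative and equals the identity on $|x|\le n$. Moreover $|\na a_n|\lec|x|$, $|\De a_n|\lec1$ and $|\De^2a_n|\lec n^{-2}$. Hence
\[
 2\bK(U(0))\le\liminf_n\bW_{a_n}(u(t_n))\le0.
\]
If $\s=1$, then $\bI(U(0))<\sE_*(\mu)$ by \eqref{I bound}, so $\|\na U(0)\|_2\le1$ by Lemma \ref{var}(2). For either sign, Lemma \ref{var}(1) now gives $\|U(0)\|_{H^1}^2\lec\mu$. By the conservation laws, \eqref{GN} and continuity, $\|U(t)\|_{H^1}^2\lec\mu$ for all $t$.

Thus Lemma \ref{late small} applies to $u(t+t_n)$ with both of its parameters $O(\sqrt\mu)$, the constants being independent of $u$. If $\mu_\star$ is small, the hypotheses of Proposition \ref{crit} hold at $T=t_n+\tau$ for suitable large $\tau$ and $n$. So $u$ scatters to a small soliton, and Theorem \ref{main} is proved. \qed

\section{Dynamics slightly above the excited energy}
We prove Theorem \ref{above}. We may assume that $\de$ is small. If the theorem fails, there are forward global solutions $u_n$ satisfying neither (2) nor (3), with
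\[
 \bM(u_n)\to0,\qquad \limsup_n\bM(u_n)\bE(u_n)\le\bM(Q)\bE^0(Q).
\]
Rescale them to $v_n$ by \eqref{rescale}. Then $\ka_n\to0$, and \eqref{normal} holds with some $\e_n\to0$.

By Proposition \ref{bounded}, for large $n$ the solution $v_n$ is eventually bounded in $H^1$ by an absolute constant. Since (3) fails, the same proposition gives arbitrarily large times at which $\alpha(v_n)\le-c\de$. Translate a sufficiently large such time to $0$. We obtain a late sequence, still denoted by $v_n$, with
\[
 \|\na v_n(0)\|_2^2\le\|\na Q\|_2^2-c\de.
\]
We claim that, along a subsequence,
\begin{equation}\label{vanish}
 \lim_{t\to\I}\limsup_n\|v_n(t)\|_4=0.
\end{equation}
If $v_n(t)\to0$ in $L^4$ for every $t$, there is nothing to prove. Otherwise Lions' lemma gives a subsequence and points $y_n$ with $v_n(t,\cdot+y_n)\weakto U(t)$, where $U\ne0$ solves \eqref{free}. We have $\|U\|_2\le\|Q\|_2$ and $\|\na U(0)\|_2<\|\na Q\|_2$. By \eqref{GN}, both $U(0)$ and, for large $n$, $v_n(0,\cdot+y_n)-U(0)$ have non-negative $\bE^0$. The Brezis--Lieb lemma gives $0\le\bE^0(U)\le\bE^0(Q)$.

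By Lemma \ref{no incoming}, $U$ does not scatter as $t\to-\I$. So (F2) forces $\bM(U)=\bM(Q)$ and $\bE^0(U)=\bE^0(Q)$, and then (F3) shows that $U$ scatters as $t\to\I$. Since no mass is lost in the limit, $v_n(t,\cdot+y_n)\to U(t)$ strongly in $L^2$, and hence in $L^4$. As $\|U(t)\|_4\to0$, we obtain \eqref{vanish}.

Now Lemma \ref{late small} applies with $b=0$. The $L^8_tL^4$ norm is invariant under \eqref{rescale}, so $u_n$ satisfies the hypotheses of Proposition \ref{crit} at some time when $n$ is large. Then $u_n$ scatters to a small soliton, a contradiction. \qed

\section{Genericity of the assumptions}
We prove Theorem \ref{generic}. In the radial class, all perturbations below are radial and the operators act on radial functions.

\subsection{Openness and the linear conditions}
Condition (A1) is open, and $N$ is locally constant under it, by the Birman--Schwinger principle. Simple eigenvalues and their eigenfunctions depend continuously on $V$. Under (A2), the signs of the $\la_m$, $m\in\cM$, persist under small perturbations. They determine $\cM$ and $\cR$, because each $m\notin\cM$ satisfies $n\prec m$ for some $n\in\cR$. The functions in \eqref{def G} are continuous in $V$ with values in $\Sigma$. By the limiting absorption principle, $\Gamma_m$ is continuous as well. So (A1)--(A3) define an open set.

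For the density we may start with $V\in C_c^\I$. Condition (A1) holds for $tV$ except for a discrete set of $t$. A multiple eigenvalue is split by any small perturbation $W\in C_c^\I$ that does not act as a scalar on its eigenspace. After finitely many such steps, all eigenvalues are simple.

Outside the support of $V$, expand $\phi_j$ in spherical harmonics. This shows that the mean of $\phi_j^2$ over $|x|=r$ is asymptotic to $c_jr^{-2}e^{-2\sqrt{-e_j}\,r}$, where $c_j>0$ by unique continuation. So the functions $\phi_j^2$ are linearly independent. The derivative of $e_j$ in the direction $W$ is $\int W\phi_j^2dx$. Hence $V\mapsto(e_j)_j$ is a submersion, and a further small perturbation makes the $e_j$ rationally independent, which implies (A2).

It remains to approximate a given $V\in C_c^\I$ satisfying (A1) and (A2) by potentials satisfying (A3).

\subsection{An almost resonant narrow well}
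Let $R(E):=(H-E)^{-1}$, understood as $R(E+i0)$ for $E>0$. In the radial class we subtract from it the poles belonging to eigenfunctions orthogonal to the radial functions; this does not change its action on the latter. The kernel of $R(E)$ is symmetric. By the resolvent identity and the compact support of $V$,
\begin{equation}\label{kernel}
 R(E;x,y)=\frac1{4\pi|x-y|}+k(E;x,y),\qquad |k(E;x,y)|\lec\LR{x}^{-1}\quad(|y|\le1),
\end{equation}
with $k$ continuous. Also $R(E)$ is bounded from $L^{4/3}$ to $L^4$, since the free resolvent is \cite{KRS}. These bounds are uniform for $E$ in compact subsets of $\{\re E<0\}\cup(0,\I)$ that avoid the $e_j$.

For $\la>0$, $\im k(\la;x,x)$ is a positive multiple of the mean square at $x$ of the distorted plane waves of energy $\la$. So it is positive for large $|x|$. The zero set of each $\phi_j$ is nowhere dense. After a translation, we may therefore assume that
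\begin{equation}\label{origin}
 \phi_j(0)\ne0\quad(1\le j\le N),\qquad \im q(\la_m)>0\quad(m\in\cR),
\end{equation}
where $q(E):=k(E;0,0)$. In the radial class \eqref{origin} holds without translation, since a non-zero regular radial solution of $H\psi=E\psi$ does not vanish at the origin.

For each $m\in\cM$ with $|m|\ge3$, choose a compact interval $I_m$ centered at $\la_m$ that avoids $0$ and the $e_j$. For $m\in\cR$ require also $\im q>0$ on $I_m$. Next choose disjoint closed discs $D_j\subset\{\re E<0\}$ centered at $e_j$, so small that $\sum_jm_je_j'\in I_m$ for all these $m$ whenever $e_j'\in D_j\cap\R$. Let $\cK$ be the union of the intervals $I_m$ and the circles $\p D_j$. The limits below are uniform for $E\in\cK$.

Fix a radial $a\in C_c^\I$ with $a\ge0$, normalized so that the compact operator $K:=a(-\De)^{-1}a$ on $L^2$ has norm $1$. Its eigenvalue $1$ is simple, with a radial normalized eigenfunction $b\ge0$. Put
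\[
 \beta:=\int ab\,dx>0,\qquad w:=(-\De)^{-1}(ab)\in L^4.
\]
Then $w>0$. For a large constant $A$ and small $\e>0$, consider
\[
 H_t:=H-ta_\e^2,\qquad a_\e(x):=\e^{-1}a(x/\e),\qquad 0\le t\le t_\e:=(1+A\e)^{-1}.
\]
Write $f\otimes f$ for the operator $g\mapsto f\int fg\,dx$. By \eqref{kernel}, the unitary dilation $f\mapsto\e^{3/2}f(\e\,\cdot)$ conjugates $a_\e R(E)a_\e$ to
\[
 K_\e(E)=K+\e q(E)\,a\otimes a+o(\e).
\]
So $\|K_\e-K\|\le C\e$ on $\cK$, and we take $A>2C$. For $0<t\le t_\e$ and $E\in\cK$, a Neumann series then gives the resolvent of $H_t$:
\begin{equation}\label{Rt}
 R_t(E)=R(E)+R(E)a_\e\big(t^{-1}-a_\e R(E)a_\e\big)^{-1}a_\e R(E).
\end{equation}

By continuity of the Riesz projections, $H_t$ has exactly one eigenvalue $e_j(t)$ in $D_j$, and it is simple. Define $\la_m(t)$, $\phi_m(t)$, $G_m(t)$ and $\Gamma_m(t)$ as in Section \ref{ss:V}, using these $N$ eigenvalues and the index sets of $V$. This is possible because $\la_m(t)\in I_m$. For small $t$, they are the objects associated with the potential $V-ta_\e^2$.

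For fixed $\e$, the function $\Gamma_m(t)$ is real analytic on $[0,t_\e]$. To see this, let $\nu>0$ be small. The potentials have a common compact support. So the resolvent identity shows that $R_t(E)$ is analytic in $(t,E)$ as an operator on the algebra $e^{-\nu\LR{x}}H^2$, near the points of $\cK$ with $\re E<0$. Hence $e_j(t)$ is analytic, and so are $\phi_m(t)$ and $G_m(t)$ with values in that algebra. Near $E>0$, the free resolvent continues analytically as an operator from $e^{-\nu\LR{x}}L^2$ to $e^{\nu\LR{x}}L^2$. By the resolvent identity and the limiting absorption principle, $R_t(E)$ does too, jointly in $(t,E)$. Thus $\int G_m(t)R_t(\la_m(t))G_m(t)\,dx$ is analytic in $t$, and $\Gamma_m(t)$ is its imaginary part.

It now suffices to prove the following lemma. Indeed, it implies that each $\Gamma_m$ has finitely many zeros in $[0,t_\e]$, so that $V-ta_\e^2$ satisfies (A1)--(A3) for all small $t>0$.

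\begin{lem}
If $A$ is large and then $\e$ is small, we have $\Gamma_m(t_\e)>0$ for every $m\in\cR$.
\end{lem}
\begin{proof}
Throughout, $t=t_\e$ and $\e\to0$. It is enough to argue along a sequence on which each $e_j(t_\e)$ converges. Let $\la_m^\I\in I_m$ be the limit of $\la_m(t_\e)$.

The eigenvalue $1$ of $K$ is isolated, so $\e(1+A\e-K)^{-1}\to A^{-1}b\otimes b$ in norm. Summing the Neumann series in $K_\e-K$, we obtain
\[
 \e\big(1+A\e-K_\e(E)\big)^{-1}\to\gamma(E)\,b\otimes b,\qquad \gamma(E):=\frac1{A-\beta^2q(E)}.
\]
For large $A$, we have $\gamma>0$ on $I_m$ if $m\in\cN$, since $q$ is real there. If $m\in\cR$, then $\im\gamma>0$ on $I_m$.

Let $Tf:=\e^{3/4}f(\e\,\cdot)$ and $T'f:=\e^{9/4}f(\e\,\cdot)$. These are isometries of $L^4$ and $L^{4/3}$ respectively, and
\[
 T'(fgh)=(Tf)(Tg)(Th),\qquad \int(Tf)(T'g)\,dx=\int fg\,dx.
\]
Let $B_\e:L^2\to L^4$ be the operator with kernel $\e R(E;\e x,\e y)a(y)$. By \eqref{kernel}, $B_\e=(-\De)^{-1}a+O(\e^{1/4})$ in norm. A change of variables in \eqref{Rt} gives
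\[
 T(R_t-R)T'^{-1}=\e^{1/2}B_\e(1+A\e-K_\e)^{-1}B_\e^{\mathsf T},
\]
where $B_\e^{\mathsf T}$ is the transpose. Since $TRT'^{-1}$ is bounded uniformly in $\e$,
\begin{equation}\label{rank one}
 \e^{1/2}\,TR_t(E)T'^{-1}\to\gamma(E)\,w\otimes w
\end{equation}
in the operator norm from $L^{4/3}$ to $L^4$.

Integrate \eqref{rank one} over $\p D_j$. This gives $\e^{1/2}\,T\phi_j(t)\otimes T\phi_j(t)\to\gamma_j\,w\otimes w$, where
\[
 \gamma_j:=-\frac1{2\pi i}\oint_{\p D_j}\gamma(E)\,dE=A^{-2}\beta^2\phi_j(0)^2+O(A^{-3}).
\]
Here we used $-\frac1{2\pi i}\oint_{\p D_j}q\,dE=\phi_j(0)^2$. The number $\gamma_j$ is real, and by \eqref{origin} it is positive for large $A$. With a suitable choice of signs, it follows that $\e^{1/4}T\phi_j(t)\to\sqrt{\gamma_j}\,w$ in $L^4$.

We claim that for $m\in\cN$ with $|m|=2l+1$,
\begin{equation}\label{induct}
 \e^{l+1/4}\,T\phi_m(t)\to c_mw\quad\text{in }L^4,\qquad c_m>0.
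\end{equation}
The case $l=0$ has just been proved. Let $m\in\cM$ with $l\ge1$, and assume \eqref{induct} for the smaller values of $l$. In each term of the sum in \eqref{def G}, the values of $l$ of the three factors add up to $l-1$. Hence
\[
 \e^{l-1/4}\,T'G_m(t)\to C_mw^3\quad\text{in }L^{4/3},
\]
where $C_m$ is a non-empty sum of products of positive numbers. So $C_m>0$. If $m\in\cN$, then \eqref{rank one} gives \eqref{induct} with $c_m=\gamma(\la_m^\I)C_m\|w\|_4^4>0$. If $m\in\cR$, then \eqref{rank one} gives
\[
 \e^{2l}\,\Gamma_m(t_\e)\to\im\gamma(\la_m^\I)\,C_m^2\|w\|_4^8>0.
\]
This proves the lemma, and with it Theorem \ref{generic}.
\end{proof}

\appendix
\section{Table of Notation}
{\small
\begin{center}
\begin{tabular}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$\bM,\bE^0,\bE,\bK$ & mass, energies, virial functional & Sections 1.1, 1.2\\
$\bI,\bW_a$ & auxiliary functionals & Section 2.1\\
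$\sE_*,\sE^0$ & thresholds with and without $V$ & \eqref{def E*}, Section 2.1\\
$\cM,\cR,\cN,\la_m$ & index sets and combined frequencies & Section \ref{ss:V}\\
$\phi_m,G_m,\Gamma_m$ & correctors, sources, damping rates & \eqref{def G}, (A3)\\
$d,\alpha$ & distance to $Q$, kinetic excess & Section 2.2\\
$\Phi,\Phi_j,\Pi$ & profile, small solitons, resonant size & Section \ref{ss:small}\\
$\ka,V_\ka$ & rescaling to the mass of $Q$ & \eqref{rescale}\\
\hline
\end{tabular}
\end{center}}

\end{document}
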